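\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{propos}{Proposition}[section]
\newtheorem{lem}[propos]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[propos]{Definition}
\newtheorem{ex}[propos]{Example}
\newtheorem{rema}[propos]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\St}{St}
\numberwithin{equation}{section}

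\title[Holomorphic classification of infinite type hypersurfaces]{Stokes multipliers and holomorphic classification of hypersurfaces of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We give the biholomorphic classification of germs of holomorphically nondegenerate real-analytic hypersurfaces in $\C^N$ within an arbitrary formal class. The invariants are finitely many Stokes multipliers, and all their values occur. In $\C^2$ the result covers every Levi-nonflat germ. It yields a necessary and sufficient condition for the convergence of all formal equivalences of a hypersurface. We also show that hypersurfaces of infinite type in $\C^2$ have no complete sequence of Borel invariants, and therefore no normal form of the kind known in the finite type case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The problem of classifying germs of real hypersurfaces up to biholomorphism goes back to Poincar\'e \cite{Po}. At Levi-nondegenerate points it was solved by Cartan \cite{Ca} in $\C^2$, and by Chern and Moser \cite{CM} in $\C^N$ by means of a {\em convergent} normal form. For points of finite type in $\C^2$, Kol\'a\v r \cite{Ko} found a formal normal form, and Kossovskiy and Zaitsev \cite{KZ} found a convergent one in the presence of a transverse curve of constant type. In fact, at a finite type point of a holomorphically nondegenerate real-analytic hypersurface every formal equivalence converges, see Baouendi, Ebenfelt and Rothschild \cite{BER00}, Mir \cite{Mir}, and Baouendi, Mir and Rothschild \cite{BMR}. At such points the holomorphic classification thus coincides with the formal one. The latter is a question about finite jets, since germs that are equivalent to every finite order are formally equivalent (Zaitsev \cite{Za}).

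At points of {\em infinite type} the two classifications differ. This was discovered by Kossovskiy and Shafikov \cite{KS}, see also Kossovskiy and Lamel \cite{KL}. Sufficient conditions for convergence were given by Juhlin and Lamel \cite{JL} and by Ebenfelt, Kossovskiy and Lamel \cite{EKL}, who also constructed formal normal forms at generic infinite type points in $\C^2$. Closest to the present work is the theorem of Kossovskiy, Lamel and Stolovitch \cite{KLS}: formal equivalences of Levi-nonflat hypersurfaces in $\C^2$ are multisummable and are realized by $C^\infty$ CR-diffeomorphisms. As far as we know, the {\em holomorphic} classification has remained open, even in $\C^2$. One wants to know which invariants distinguish formally equivalent germs, which values they take, and for which hypersurfaces they are absent.

Theorems 1 and 2 below answer these questions in every dimension, with no genericity assumption. Theorem 3 shows that the answer cannot be put into the shape of a normal form.

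Let $M\subset\C^N$, $N=n+1\ge2$, be a holomorphically nondegenerate real-analytic hypersurface of infinite type at $p$. In normal coordinates $Z=(z,w)\in\C^n\times\C$ centered at $p$ (see \cite{BER}), and with $\zeta=(\chi,\tau)$ in place of $\bar Z$, its complexification $\cM$ is given by
\begin{equation}\label{M}
w=\Theta(z,\chi,\tau)=\tau+\tau^m\varphi(z,\chi,\tau),\qquad \varphi(z,0,\tau)=\varphi(0,\chi,\tau)=0,\quad \varphi(z,\chi,0)\not\equiv0 .
\end{equation}
The integer $m\geq1$ is an invariant \cite{Me}, called the {\em nonminimality order}, and $M$ contains $X=\{w=0\}$. A {\em sectorial domain of direction $\theta$} is a set
$$\{|z|<\varepsilon,\quad 0<|w|<\varepsilon,\quad |\arg w-\theta|<\varepsilon\}.$$
Objects on such domains are always taken as germs, so that $\varepsilon$ may be decreased. A function is {\em flat} if it is $O(|w|^j)$ for every $j$.

\begin{dfn}
We denote by $\fn_\theta$ the Lie algebra of pairs $V=(Y(Z),\wt Y(\zeta))$ of flat holomorphic vector fields on a sectorial domain of direction $\theta$ such that $Y+\wt Y$ is tangent to $\cM$. The {\em irregularity} of $M$ at $p$ is
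$$\iota(M,p)=\sum_{\theta\in\R/2\pi\Z}\bigl(\dim\fn_{\theta+0}-\dim\fn_\theta\bigr).$$
At a point of finite type we put $\iota(M,p)=0$.
\end{dfn}

We show in Section 3 that the algebras $\fn_\theta$ are finite-dimensional and nilpotent. The sum is finite and equals the classical irregularity of a linear differential system attached to $M$. Writing $f^\dagger(Z)=\overline{f(\bar Z)}$, we have an antilinear involution
$$\sigma\colon\fn_\theta\to\fn_{-\theta},\qquad \sigma(Y,\wt Y)=(\wt Y^\dagger,Y^\dagger).$$

\begin{dfn}
A {\em marked hypersurface} is a pair $(M^*,\wh H)$, where $M^*$ is a germ of a real-analytic hypersurface and $\wh H\colon(M,p)\to M^*$ is a formal equivalence. Two marked hypersurfaces are {\em equivalent} if $\wh H_2\circ\wh H_1^{-1}$ converges. A {\em realization} of $\wh H$ in the direction $\theta$ is a pair $\bH=(H(Z),\wt H(\zeta))$ of holomorphic maps on a sectorial domain of direction $\theta$ which sends $\cM$ into $\cM^*$ and has $\wh H$ and its conjugate as asymptotic expansions.
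\end{dfn}

\subsection{Holomorphic classification}
Our main result describes all marked hypersurfaces.

\begin{theorem}
Let $M\subset\C^N$ be a holomorphically nondegenerate real-analytic hypersurface of infinite type at $p$. There are a finite set $\cD=-\cD\subset\R/2\pi\Z$ and subalgebras $\fs_d\subset\fn_d$, $d\in\cD$, canonically associated with $(M,p)$, such that
$$\St(M,p)=\Bigl\{(V_d)\in\bigoplus\nolimits_{d\in\cD}\fs_d:\ \sigma V_d=-V_{-d}\Bigr\}$$
is a real vector space of dimension $\iota(M,p)$. For each marked hypersurface $(M^*,\wh H)$, the map $\wh H$ has a canonical realization over every arc of the complement of $\cD$. These realizations extend across the ends of the arcs, and the two which meet at $d\in\cD$ are related by
$$\bH_{d+}=\bH_{d-}\circ\exp V_d,\qquad (V_d)\in\St(M,p).$$
The Stokes multipliers $(V_d)$ have the following properties.

\smallskip\noindent{\bf (i) (completeness)} Two marked hypersurfaces are equivalent if and only if their Stokes multipliers coincide.

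\smallskip\noindent{\bf (ii) (existence)} Every element of $\St(M,p)$ is the collection of Stokes multipliers of a marked hypersurface.

\smallskip\noindent{\bf (iii) (moduli)} The group of formal automorphisms of $(M,p)$ acts on $\St(M,p)$ by polynomial transformations. Its orbits are in one-to-one correspondence with the biholomorphism classes of real-analytic germs formally equivalent to $(M,p)$. The stabilizer of a point is isomorphic to the holomorphic stability group of the corresponding germ.
\end{theorem}

In $\C^2$ holomorphic nondegeneracy only excludes the Levi-flat germ $\{\im w=0\}$. Together with the finite type results quoted above, Theorem 1 therefore gives the holomorphic classification within every formal class of real-analytic hypersurfaces in $\C^2$. We do not construct new formal normal forms.

\subsection{Criterion for convergence}
Let $\hol(M,p')$ denote the real Lie algebra of germs of infinitesimal automorphisms of $M$ at a point $p'$.

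\begin{theorem}
Let $M\subset\C^N$, $N\ge2$, be a real-analytic hypersurface and $p\in M$. All formal equivalences of $(M,p)$ onto real-analytic hypersurfaces converge if and only if $(M,p)$ is holomorphically nondegenerate and $\iota(M,p)=0$.

If $(M,p)$ is holomorphically nondegenerate and of nonminimality order $m$, then
\begin{equation}\label{bound}
\iota(M,p)\le(m-1)\dim\hol(M,p')
\end{equation}
for every $p'\in M\setminus X$ close to $p$. For $N=2$ one has $\iota(M,p)\le6(m-1)$, and this bound is attained for every $m$.
\end{theorem}

\begin{rema}
For $m=1$ we recover the convergence theorem of \cite{JL}. For arbitrary $m$, divergence can only be caused by symmetry: if there are points of $M\setminus X$ arbitrarily close to $p$ at which $M$ has no nonzero infinitesimal automorphism, then all formal equivalences of $(M,p)$ converge.
\end{rema}

\subsection{Nonexistence of a normal form}
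One might hope to label the orbits in Theorem 1(iii) by numbers, or to select a representative in each of them. This fails already in $\C^2$.

\begin{theorem}
For every irrational $\alpha>0$ there is a Levi-nonflat real-analytic hypersurface $M\subset\C^2$ containing the circle $\{|z|=1,\ w=0\}$ with the following properties. The germs of $M$ at the points of this circle are all formally equivalent. The germs at $(z_0,0)$ and $(z_1,0)$ are biholomorphically equivalent if and only if
$$z_1/z_0\in e^{2\pi i\alpha\Z}.$$
Consequently, no sequence of biholomorphic invariants which are Borel functions of the Taylor coefficients of the defining function separates the equivalence classes of germs of real-analytic hypersurfaces in $\C^2$.
\end{theorem}

\begin{rema}
Suppose that a normal form is assigned to each germ in a Borel way, and that two germs are equivalent exactly when their normal forms are related by a fixed real algebraic group acting polynomially on jets. This is the situation in \cite{CM} and in \cite[Theorem 1]{KZ}. The orbits of $j$-jets can be labeled by a semialgebraic map. The labels for all $j$ determine the orbit of the normal form, because the group elements matching two $j$-jets form a decreasing sequence of algebraic sets. By Theorem 3, {\em no such normal form exists for hypersurfaces of infinite type}. Theorem 3 also contrasts with the minimal holomorphically nondegenerate case, where the points of $M$ equivalent to a given one form a locally closed submanifold (Della Sala, Juhlin and Lamel \cite{DJL}).
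\end{rema}

\begin{rema}
Theorem 1 is modeled on the classifications of irregular linear systems (Birkhoff, Malgrange and Sibuya, see \cite{BV}), of parabolic germs (\'Ecalle and Voronin, see \cite{Vo}) and of saddle-nodes (Martinet and Ramis \cite{MR}). Section 4 adapts the theorem of Loday-Richaud \cite{LR} on Stokes cocycles and the approach of Malgrange and Ramis \cite{MaR} to summation. Complete differential systems for CR-maps are due to Han \cite{Han}, and singular ones were used at infinite type points in \cite{Eb,ELZ,KLS}. For $N=2$, sectorial realizations were obtained in \cite{KLS}. Section 6 uses the idea of \cite{KS,KS2} of building hypersurfaces from linear differential equations.
\end{rema}

\section{Sectorial realization of formal equivalences}

In Sections 2--4, $M$ is as in Theorem 1. There is a $k$ such that $M$ is $k$-nondegenerate outside a proper real-analytic subset \cite[Theorem 11.5.1]{BER}. Take a real-analytic curve in $M$ through $p$, transverse to the complex tangent and not contained in this subset. Choose the normal coordinates so that this curve is $\{z=0,\ \im w=0\}$ \cite[Lemma 4.1]{LM}. Since $\cM$ is also given by $\tau=\bar\Theta(\chi,Z)$, we then have
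\begin{equation}\label{rank}
\operatorname{rank}\bigl(\partial_\chi^\beta\bar\Theta_Z(0,0,w)\bigr)_{|\beta|\le k}=N\quad\text{for small }w\ne0 .
\end{equation}
A change of normal coordinates multiplies $w$ by a unit with real value at $0$. It thus preserves germs of sectorial domains, up to a shift of all directions by $\pi$, and our choice is no restriction.

We call a holomorphic function on a sectorial domain {\em regular} if each of its derivatives is bounded. For germs this is the same as having an asymptotic expansion $\sum f_j(z)w^j$, uniform in $z$, with holomorphic $f_j$. A regular function is flat if and only if its Taylor series at $0$ vanishes. In each direction, the regular maps of the form $\id+O(w^2)$ form a group. For a formal series or a regular function $f$, we denote by $f^K$ the sum of the terms of degree at most $K$ in $w$, and we put
$$T_Kf=w^{-K}(f-f^K).$$

\subsection{An implicit function lemma}
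The following lemma is a variant of Tougeron's implicit function theorem, in the spirit of \cite{DL}.

\begin{lem}\label{ift}
Let $R(Z,x,y)$ be a $\C^a$-valued function, holomorphic near $(0,x_0,y_0)\in\C^N\times\C^a\times\C^s$. Let $\wh x(Z)$ and $\wh y(w)$ be formal series with constant terms $x_0,y_0$ such that
$$R(Z,\wh x,\wh y)=0,\qquad \delta:=\det R_x(Z,\wh x,\wh y)\ne0 .$$
Then all the truncations $\wh x^K$ converge, and for each large $K$ there is a holomorphic germ $\Phi(Z,v)$ at $0$ with
$$\wh x(Z)=\Phi(Z,T_K\wh y(w)).$$
The same formula holds for every regular solution $(x(Z),y(w))$ with Taylor series $(\wh x,\wh y)$.
\end{lem}

\begin{proof}
{\em Step I.} Let $e$ be the order of $\delta$ at $0$, and let $K\ge e$. The analytic system $R(Z,x,\wh y^K(w))=w^{K+1}x'$ in the unknowns $x,x'$ has a formal solution with $x=\wh x$. By Artin's theorem \cite{Ar}, it has a convergent solution in which $x=x^\flat$ agrees with $\wh x$ through degree $e$. Subtracting, we get $B\cdot(\wh x-x^\flat)\equiv0 \bmod w^{K+1}$, where the matrix $B$ agrees with $R_x(Z,\wh x,\wh y)$ through degree $e$. Thus $\det B$ is not divisible by $w^{e+1}$, and Cramer's rule gives $\wh x\equiv x^\flat\bmod w^{K+1-e}$. As $K$ is arbitrary, all the truncations of $\wh x$ converge.

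\smallskip\noindent{\em Step II.} Write $\delta=w^b\delta_0(z)+O(w^{b+1})$ with $\delta_0\ne0$, and fix $K\ge2b+2$. With $A=R_x(Z,\wh x^K,\wh y^K+w^Kv)$ we have
$$R\bigl(Z,\wh x^K+w^{b+1}h,\wh y^K+w^Kv\bigr)=w^{b+1}Ah+O(w^{2b+2}).$$
Multiplying by the adjugate of $A$ and dividing by $w^{2b+1}$, we see that $R=0$ implies
\begin{equation}\label{hensel}
\delta_1(Z,v)\,h=w\,S(Z,v,h),\qquad \delta_1(z,0,v)=\delta_0(z).
\end{equation}
Here $\delta_1$ and $S$ are holomorphic for $z$ in a polydisc $U$ and small $w,v,h$.

The series $w^{-b-1}(\wh x-\wh x^K)=\sum_{j\ge1}h_j(z)w^j$ solves \eqref{hensel} with $v=T_K\wh y$. The equation determines the $h_j$ recursively as elements of $\mathcal O(U)[1/\delta_0]$. By Step I they are holomorphic at $0$. Their poles therefore lie on those irreducible components of $\{\delta_0=0\}\subset U$ which miss $0$. The components are locally finite, so all the $h_j$ are holomorphic in one smaller polydisc $U'$.

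\smallskip\noindent{\em Step III.} After a linear change of $z=(z',z_n)$, we may assume that $\delta_0(0,z_n)\neq0$ for $0<|z_n|\le\varepsilon_0$, and that this disc lies in $U'$. By the implicit function theorem, \eqref{hensel} has a unique small solution $h(Z,v)$, holomorphic near $\{z'=0,\ 0<|z_n|\le\varepsilon_0,\ w=0,\ v=0\}$. Put
$$\Phi(Z,v)=\wh x^K(Z)+\frac{w^{b+1}}{2\pi i}\int_{|t|=\varepsilon}\frac{h(z',t,w,v)}{t-z_n}\,dt .$$
The germ of $\Phi$ at $0$ is independent of $\varepsilon\in(0,\varepsilon_0]$. The coefficients of $h(Z,T_K\wh y(w))$ in powers of $w$ obey the recursion of Step II, so they are the $h_j$. Cauchy's formula gives $\Phi(Z,T_K\wh y)=\wh x$.

For a regular solution, $w^{-b-1}(x-\wh x^K)$ and $T_Ky$ satisfy \eqref{hensel} and tend to zero with $w$. Hence the first of them equals $h(Z,T_Ky(w))$ near a small circle $\{z'=0,\ |z_n|=\varepsilon\}$, and Cauchy's formula applies again.
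\end{proof}

\subsection{Reduction to a singular differential equation}
Fix a marked hypersurface $(M^*,\wh H)$. The pair formed by $\wh H$ and its conjugate will be called the {\em formal realization}. For a formal or sectorial realization $\bH$, let
$$J(w)=\bigl(j^{2k}H(0,w),\,j^{2k}\wt H(0,w)\bigr)$$
be the vector of all partial derivatives of order at most $2k$ along the $w$-axis.

\begin{propos}\label{reduction}
For all large $K$ there exist holomorphic germs $\Phi,\wt\Phi,\Psi$ and an integer $b\geq1$ such that every formal or sectorial realization of $\wh H$ satisfies, with $v=T_KJ$,
\begin{equation}\label{system}
H(Z)=\Phi(Z,v(w)),\qquad\wt H(\zeta)=\wt\Phi(\zeta,v(\tau)),\qquad w^bv'=\Psi(w,v).
\end{equation}
\end{propos}

\begin{proof}
Let $\rho^*(Z^*,\zeta^*)$ be a complexified defining function of $M^*$. A realization satisfies
\begin{equation}\label{basic}
\rho^*\bigl(H(Z),\wt H(\chi,\bar\Theta(\chi,Z))\bigr)=0 .
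\end{equation}
Applying $\partial_\chi^\beta$ with $|\beta|\le k$, we get identities
$$R_\beta\bigl(Z,\chi,H(Z),j^k\wt H(\zeta)\bigr)=0\quad\text{on }\cM,$$
with holomorphic $R_\beta$ independent of the realization. Differentiating \eqref{basic} in $Z$ gives $\rho^*_{Z^*}H_Z=c\,\bar\Theta_Z$ with a scalar factor $c$, and $c(0)\ne0$ because $H_Z(0)$ is invertible. By the Leibniz rule, the rows in \eqref{rank} are linear combinations of the rows $(\partial_{Z^*}R_\beta)H_Z$. We can thus select an $N$-tuple $R$ of the functions $R_\beta$ such that $\det R_{Z^*}$, evaluated on the formal realization at $z=\chi=0$, is a nonzero series in $w$. By conjugation, there is a similar system $\wt R(\zeta,z,\wt H(\zeta),j^kH(Z))=0$. Lemma \ref{ift}, applied to $R$ at $\chi=0$ and to $\wt R$ at $z=0$, gives the first two formulas in \eqref{system}.

Call an expression in the derivatives of $\bH$ at $(0,w)$ {\em admissible} if it equals $w^{-a}f(w,v(w))$, where the integer $a$ and the holomorphic germ $f$ do not depend on the realization. Admissible expressions form a ring. If $K$ exceeds the orders in $w$ of $\det R_{Z^*}$ and $\det\wt R_{\zeta^*}$ at $z=\chi=0$, then each of these determinants is a power of $w$ times a unit in $(w,v)$, and so is invertible in this ring.

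Put $z=0$ in $\wt R=0$:
$$\wt R\bigl((\chi,w),0,\wt H(\chi,w),j^kH(0,w)\bigr)=0 .$$
Differentiating and solving for the highest derivative, we find by induction that $\partial_\chi^\beta\partial_w^j\wt H(0,w)$ is admissible for all $\beta$ and all $j\le k$. Next, with $\Theta=\Theta(z,\chi,w)$, we have
$$R\bigl((z,\Theta),\chi,H(z,\Theta),j^k\wt H(\chi,w)\bigr)=0 .$$
In the same way, this shows that all Taylor coefficients in $(z,\chi)$ of
$$H(z,\Theta)=\sum_{\gamma,j}\frac{\partial_z^\gamma\partial_w^jH(0,w)}{\gamma!\,j!}\,z^\gamma(\Theta-w)^j$$
are admissible.

Order the monomials in $(z,\chi)$ by degree and then lexicographically. Let $c_0(w)z^\mu\chi^\nu$, $c_0\not\equiv0$, be the lowest term of $\Theta-w$. By \eqref{M}, $\nu\ne0$. Hence the lowest monomials $z^{\gamma+j\mu}\chi^{j\nu}$ of the series $z^\gamma(\Theta-w)^j$ are pairwise distinct. Comparing their coefficients gives a triangular system whose diagonal entries are powers of $c_0$. It follows that all derivatives of $H$ at $(0,w)$ are admissible, and by symmetry so are those of $\wt H$. In particular $J'$ is admissible, which gives the differential equation in \eqref{system}.
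\end{proof}

By Lemma \ref{ift}, the truncation $\wh H^1$ is a biholomorphic germ. Composing with its inverse, we may replace any marked hypersurface by an equivalent one with
\begin{equation}\label{tangent}
\wh H=\id+O(w^2).
\end{equation}

\subsection{Existence of realizations}
We use the following theorem of Ramis and Sibuya \cite{RS}, which also follows from Braaksma's theorem \cite{Br}. {\em If $F$ is holomorphic at $0$ and the system $w^bu'=F(w,u)$ has a formal solution $\wh u$ with $\wh u(0)=0$, then in a small sector around any direction it has a holomorphic solution asymptotic to $\wh u$.} Since \eqref{basic} imposes more conditions than \eqref{system}, we first remove the superfluous unknowns.

\begin{propos}\label{exist}
A formal equivalence $\wh H$ has a realization in every direction.
\end{propos}

\begin{proof}
For a tuple $\wh y$ of formal series in $w$, let $\cR(\wh y)$ be the ring of all series $f(w,T_L\wh y(w))$, where $L\geq0$ and $f$ is a holomorphic germ. We have $T_L\wh y=w(c+T_{L+1}\wh y)$ with a constant $c$. Hence $L$ can always be increased, and an element of $\cR(\wh y)$ which vanishes at $0$ remains in $\cR(\wh y)$ after division by $w$. Consequently $\cR(\wh u)\subset\cR(\wh y)$ whenever the components of $\wh u$ lie in $\cR(\wh y)$.

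Let $\wh v$ correspond to the formal realization, and put $\cR=\cR(\wh v)$. By \eqref{system}, $\cR$ is closed under differentiation. Choose a tuple $\wh u=(\wh u_1,\dots,\wh u_s)$ with $\cR(\wh u)=\cR$ and with $s\ge0$ minimal. Replacing $\wh u$ by $T_L\wh u$ for a large $L$, we get
$$\wh v=f(w,\wh u),\qquad w^L\wh u'=F(w,\wh u)$$
with holomorphic $f$ and $F$.

No nonzero holomorphic germ $P(w,u)$ vanishes on $\wh u$. Indeed, by Taylor's formula not all $u$-derivatives of such a $P$ vanish on $\wh u$. After replacing $P$ by one of its derivatives and renumbering, we would have $P(w,\wh u)=0$ and $P_{u_s}(w,\wh u)\neq0$. Lemma \ref{ift} would then give $\wh u_s\in\cR(\wh u_1,\dots,\wh u_{s-1})$, contrary to the minimality of $s$.

Now let $u$ be a sectorial solution of $w^Lu'=F(w,u)$ asymptotic to $\wh u$. Define $\bH$ by the first two formulas in \eqref{system}, with $v=f(w,u)$. After the derivatives of $u$ are eliminated by the differential equation, each Taylor coefficient in $(z,\chi)$ of the left-hand side of \eqref{basic} takes the form $w^{-a}P(w,u(w))$ with $P$ holomorphic. The same computation for the formal realization gives $P(w,\wh u)=0$. Hence $P=0$, and $\bH$ satisfies \eqref{basic}.
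\end{proof}

\section{Flat automorphisms and the irregularity}

Let $\Lambda_\theta$ be the group of realizations, in the direction $\theta$, of the identity map of $M$. The groups $\Lambda_\theta$ and the algebras $\fn_\theta$ are the stalks of $2\pi$-periodic sheaves $\Lambda$ and $\fn$ on $\R$. A flat vector field has a flow for all complex times in any bounded set, on a smaller sectorial domain. This defines $\exp\colon\fn\to\Lambda$. In this section $f\lesssim g$ means that $|f|\le|w|^{-a}|g|$ for some $a$ and all small $w$.

\subsection{The associated linear system}
Apply Proposition \ref{reduction} to $\wh H=\id$. Then $\Phi(Z,0)=Z$, $\wt\Phi(\zeta,0)=\zeta$ and $\Psi(w,0)=0$. For $g\in\Lambda_\theta$ denote the corresponding flat function by $v(g)$. For a pair $V$ of vector fields put $v(V)=w^{-K}j^{2k}V(0,w)$.

For a solution $v$ of $w^bv'=\Psi(w,v)$, consider the pair $(\Phi(Z,v(w)),\wt\Phi(\zeta,v(\tau)))$. We require that it satisfy \eqref{basic}, and that its vector $T_KJ$ be equal to $v$. Expand the first requirement in $(z,\chi)$, eliminate the derivatives of $v$ in both, and clear the powers of $w$. The result is a countable family of equations
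$$C_i(w,v)=0,$$
where the $C_i$ are holomorphic in a common neighborhood of $0$ and $C_i(w,0)=0$. We enlarge the family so that it is closed under the derivation $w^b\partial_w+\Psi\cdot\partial_v$. Every $v(g)$ satisfies all these equations.

Let $\cK$ be the field of meromorphic germs in $w$. Put
$$l_i(w)=\partial_vC_i(w,0),\qquad E=\bigcap_i\ker l_i\subset\cK^{\dim v},\qquad\nabla=\frac d{dw}-w^{-b}\Psi_v(w,0).$$
With each $l_i$ the family contains $w^bl_i'+l_i\Psi_v(w,0)$. Hence $\nabla E\subset E$, and $(E,\nabla)$ is a meromorphic linear system. Let $r$ be its rank.

For a sectorial solution $v$ of this system, the linearized equations say that
\begin{equation}\label{Vv}
V=\bigl(\Phi_v(Z,0)v(w),\ \wt\Phi_v(\zeta,0)v(\tau)\bigr)
\end{equation}
is tangent to $\cM$ and that $v(V)=v$. Conversely, let $V\in\fn_\theta$. Differentiating the equations for $\exp tV$ at $t=0$, we see that $v(V)$ is a solution of $(E,\nabla)$ and that \eqref{Vv} holds. Thus {\em $\fn$ is the sheaf of flat solutions of $(E,\nabla)$}.

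Solutions continue along all paths in a fixed punctured disc. At a point $p'\in M\setminus X$ near $0$, both $w$ and $\bar w$ lie in one narrow sector around a real half-axis. There \eqref{Vv} embeds the space of solutions into $\C\otimes\hol(M,p')$, and so
\begin{equation}\label{r}
r\le\dim\hol(M,p').
\end{equation}

By the Hukuhara--Turrittin theorem \cite[Theorem 19.1]{Wa}, there are polynomials $q_1,\dots,q_r$ in a fractional power of $1/w$, without constant terms and permuted by the monodromy, with the following property. In a small sector around any $\theta\in\R$, the system has a basis of solutions $e^{q_j}b_j(w)$ such that the matrix of the frame $(b_j)$ in a meromorphic basis of $E$, and its inverse, are $\lesssim1$. Denote the corresponding fields \eqref{Vv} by $W_j$.

Let $c_jw^{-\kappa_j}$ be the leading term of $q_j$, with $c_j=\kappa_j=0$ if $q_j=0$. We say that $q_j$ {\em decays} at $\theta$ if $\re(c_je^{-i\kappa_j\theta})<0$. For $q_j\ne0$ these directions form open intervals of length $\pi/\kappa_j$, which we call {\em decay intervals of level $\kappa_j$}. They are counted with multiplicity, once for each $j$. Their endpoints are the {\em Stokes directions}, and their midpoints are the {\em singular directions}. We let $\cD$ be the set of singular directions.

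Since $a_je^{q_j}\lesssim\sum_ia_ie^{q_i}b_i$, we obtain
\begin{equation}\label{basis}
\fn_\theta=\operatorname{span}\{W_j:\ q_j\text{ decays at }\theta\}.
\end{equation}
Therefore $\iota(M,p)$ is the number of decay intervals modulo $2\pi$, that is,
\begin{equation}\label{iota}
\iota(M,p)=\kappa_1+\dots+\kappa_r .
\end{equation}

Let $0<\lambda_1<\dots<\lambda_\ell$ be the distinct levels. Let $\fn^i\subset\fn$ consist of the fields which are locally $O(\exp(-c|w|^{-\lambda_i}))$ for some $c>0$, and put $\fn^{\ell+1}=0$. The stalk $\fn^i_\theta$ is spanned by the $W_j$ in \eqref{basis} with $\kappa_j\ge\lambda_i$. In particular $\fn^1=\fn$. By the Cauchy estimates, each $\fn^i$ is an ideal.

\subsection{The exponential map}

\begin{propos}\label{exp}
The Lie algebra $\fn_\theta$ is nilpotent, and $\exp\colon\fn_\theta\to\Lambda_\theta$ is bijective. Composition in $\Lambda_\theta$ is given by the Campbell--Hausdorff formula.
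\end{propos}

\begin{proof}
{\em Step I.} Choose a $\cK$-linear projection $\pi_E$ onto $E$. The $\cK$-linear maps $1-\pi_E$ and $\nabla\pi_E-\pi_E\nabla$ vanish on $E$, so their rows are finite combinations of the $l_i$. For $v=v(g)$, the nonlinear equations give $l_iv\lesssim|v|^2$ and $\nabla v\lesssim|v|^2$. Hence
$$v-\pi_Ev\lesssim|v|^2,\qquad\nabla(\pi_Ev)\lesssim|v|^2 .$$
Let $y=y(g)$ be the coordinate vector of $\pi_Ev(g)$ in the frame $(b_j)$, and define $y(V)$ in the same way. As $v$ is flat, we get
\begin{equation}\label{almost}
y\lesssim v\lesssim y,\qquad y'-\operatorname{diag}(q_j')\,y\lesssim|y|^2 .
\end{equation}
In particular, if $y(g)$ vanishes on a ray, then $v(g)=0$ and $g=\id$.

Let $V\in\fn_\theta$. By Gronwall's inequality, $|v(V)|$ changes by a bounded factor on the disc of radius $|w|^{b+1}$ about $w$. Use \eqref{Vv} and the Cauchy estimates on the polydisc of this radius about $(0,w)$. On half of the polydisc, each derivative of $V$ is $\lesssim v(V)(w)$, and each derivative of $\exp V-\id-V$ is $\lesssim|v(V)(w)|^2$. For $W\in\fn_\theta$ and $g\in\Lambda_\theta$ it follows that
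\begin{gather}
y([V,W])\lesssim|y(V)|\,|y(W)|,\label{bracket}\\
y(\exp V\circ g)-y(V)-y(g)\lesssim|y(V)|\bigl(|y(V)|+|y(g)|\bigr).\label{product}
\end{gather}

\smallskip\noindent{\em Step II.} Suppose that in a sequence of nonzero solutions each term is $o(\cdot)$ of the preceding one along a ray. Then the terms are linearly independent, so there are at most $r$ of them. By \eqref{bracket}, $y([V,W])=o(|y(W)|)$, and hence $\fn_\theta$ is nilpotent.

Let $V*W$ be the Campbell--Hausdorff polynomial, with the sign of the bracket appropriate for flows. For $V,W$ in a bounded set, $\exp V\circ\exp W$ and $\exp(V*W)$ are defined on a common sectorial domain and are holomorphic in $(V,W)$. At each point they agree for small $V,W$, so they agree identically. By \eqref{product} with $g=\id$,
\begin{equation}\label{first}
y(\exp V)=y(V)+o(|y(V)|).
\end{equation}
Thus $\exp$ is an injective homomorphism of $(\fn_\theta,*)$ into $\Lambda_\theta$.

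\smallskip\noindent{\em Step III.} Assume that $\theta$ is not a Stokes direction, and let $g\in\Lambda_\theta$, $g\ne\id$. By \eqref{almost}, on the ray $\arg w=\theta$ the function $y=y(g)$ solves a {\em linear} system
$$y'=\bigl(\operatorname{diag}(q_j')+B\bigr)y$$
with a continuous matrix $B\lesssim y$. Indeed, one can take $B=(y'-\operatorname{diag}(q_j')y)\,\bar y^{\,t}/|y|^2$, and $B=0$ where $y=0$.

In the variable $1/|w|$ the perturbation is integrable, and the real parts of the differences of the diagonal entries eventually do not change sign. By Levinson's theorem \cite[Theorem 1.3.1]{Ea}, such a system has a fundamental matrix $(I+o(1))\operatorname{diag}(e^{q_j})$. Hence
$$y(g)=y(V)+o(|y(V)|)$$
on the ray, for some nonzero $V=\sum a_jW_j$. Then $y(V)$ is flat on the ray. Since $\theta$ is not a Stokes direction, $V\in\fn_\theta$.

By \eqref{product}, $g_1=\exp(-V)\circ g$ satisfies $y(g_1)=o(|y(V)|)$. If $g_1\neq\id$, we repeat the argument. By the first remark in Step II, we reach the identity after at most $r$ repetitions. So $g$ is a product of exponentials, and hence an exponential.

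\smallskip\noindent{\em Step IV.} Let $\theta$ be a Stokes direction, and let $g\in\Lambda_\theta$, $g\ne\id$. By Steps II and III, $g=\exp V$ over an interval $(\theta,\theta+\varepsilon)$, for a single field $V=\sum a_jW_j$. Let $\lambda_i$ be the least level which occurs in $V$.

The function $v(g)$ is bounded in a sector around $\theta$, and is exponentially small of order $\lambda_i$ in a subsector. Apply the two-constants theorem in the parts $\rho/2<|w|<2\rho$ of the sector, which are similar to one another. It gives $|v(g)|\le\exp(-c|w|^{-\lambda_i})$ in a whole sector around $\theta$, with a fixed $c>0$.

By \eqref{first}, for each $j$ with $a_j\ne0$ and $\kappa_j=\lambda_i$ we get $\re(c_je^{-i\lambda_i\theta'})\le-c$ for all $\theta'>\theta$ near $\theta$. So these $q_j$ decay at $\theta$, and the part $W$ of level $\lambda_i$ of $V$ belongs to $\fn_\theta$. The element $\exp(-W)\circ g\in\Lambda_\theta$ lies in $\exp\fn^{i+1}$ to the right of $\theta$. Descending induction on $i$ finishes the proof.
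\end{proof}

\subsection{Bound for the levels}

\begin{propos}\label{levels}
One has $\kappa_j\le m-1$ for all $j$.
\end{propos}

\begin{proof}
Suppose that $\kappa=\kappa_j>m-1$. Write $W_j=(e^{q_j(w)}Y(Z),e^{q_j(\tau)}\wt Y(\zeta))$, so that $Y,\wt Y\lesssim1$. Tangency to $\cM$ reads
\begin{equation}\label{tang}
\Theta_\zeta(z,\zeta)\cdot\wt Y(\zeta)=e^{q_j(\Theta)-q_j(\tau)}\,(-\Theta_z,1)\cdot Y(z,\Theta).
\end{equation}
By \eqref{M}, $q_j(\Theta)-q_j(\tau)=\tau^{m-1-\kappa}(\psi(z,\chi)+o(1))$ as $\tau\to0$. Here $\psi=-\kappa c_j\varphi(z,\chi,0)$ if $m\ge2$, and $\psi=c_j\bigl((1+\varphi(z,\chi,0))^{-\kappa}-1\bigr)$ if $m=1$.

The function $\psi$ is nonconstant and vanishes at $0$, so it takes all small values. Hence, for $\tau$ in a narrow sector, \eqref{tang} is flat on a nonempty open set of small $(z,\chi)$. Its left-hand side grows at most like a power of $1/|\tau|$ on a full polydisc. By the two-constants theorem, it is flat for all small $(z,\chi)$.

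Differentiate in $z$ at $z=0$ and use the conjugate of \eqref{rank}. We find that $\delta(\zeta)\wt Y(\zeta)$ is flat for a holomorphic $\delta$ with $\delta(0,\tau)\not\equiv0$. So all derivatives of $\wt Y$ at $(0,\tau)$ are flat. By symmetry the same holds for $Y$. Then $b_j=e^{-q_j}v(W_j)$ is flat, which contradicts $1\lesssim b_j$.
\end{proof}

\section{Stokes multipliers}

Put $\Lambda^i=\exp\fn^i$. By Proposition \ref{exp}, these are normal subsheaves of $\Lambda$, and $\Lambda^i/\Lambda^{i+1}=\exp(\fn^i/\fn^{i+1})$. A {\em torsor} under a sheaf of groups is a sheaf with nonempty stalks on which the groups act simply transitively from the right. By Proposition \ref{exist}, the realizations of a formal equivalence form a $\Lambda$-torsor. Our aim is to single out canonical sections of it. In this section $\ell\ge1$.

\subsection{The case of one level}
By \eqref{basis}, each quotient $\fn^i/\fn^{i'}$ is locally a direct sum of constant sheaves on open intervals, extended by zero. So a section over an interval is determined by its germ at any point, and the sheaf is constant between consecutive Stokes directions. Fix $i$, and write $\fq=\fn^i/\fn^{i+1}$ and $\lambda=\lambda_i$. In this subsection decay intervals are those of level $\lambda$.

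\begin{lem}\label{split}
Let $b-a=\pi/\lambda$, and assume that $(a,b)$ is not a decay interval. Then $\Gamma([a,b],\fq)=0$, and for every $\theta\in[a,b]$
$$\fq_\theta=\Gamma([a,\theta],\fq)\oplus\Gamma([\theta,b],\fq).$$
The dimension of $\Gamma([a,\theta],\fq)$ is the number of decay intervals containing $[a,\theta]$.
\end{lem}

\begin{proof}
Suppose that $\fq$ has a nonzero section over $[a,b]$. Lift it locally to $V=\sum a_jW_j\in\fn^i$ and put
$$h(\theta)=\lim_{\rho\to0}\rho^\lambda\log|v(V)(\rho e^{i\theta})|=\max\bigl\{\re(c_je^{-i\lambda\theta}):\ a_j\ne0,\ \kappa_j=\lambda\bigr\}.$$
This function depends neither on the lift nor on the basis, and it is negative on $[a,b]$. Locally it is a maximum of solutions of $h''+\lambda^2h=0$, so $h''+\lambda^2h$ is a nonnegative measure. Integrating it against $\sin\lambda(\theta-a)$ gives $h(a)+h(b)\ge0$, a contradiction. Thus $\Gamma([a,b],\fq)=0$, and the two subspaces of $\fq_\theta$ in the statement meet only in $0$.

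Let $I$ be $[a,\theta]$ or $[\theta,b]$. Subdivide $I$ by finitely many vertices, including its ends and all Stokes directions in it. A section over $I$ is a collection of germs at the vertices which agree on each open edge. So $\dim\Gamma(I,\fq)$ is at least the sum of the dimensions of the stalks at the vertices minus the corresponding sum over the edges. No decay interval is contained in $I$. Hence a decay interval contributes $1$ to this difference if it contains $I$, and $0$ otherwise.

Each decay interval through $\theta$ contains exactly one of the points $a,b$. The two lower bounds therefore add up to $\dim\fq_\theta$. So both are equalities, and the lemma follows.
\end{proof}

\begin{lem}\label{section}
A torsor under $\exp\fq$ over an interval $[a,b]$ as in Lemma \ref{split} has exactly one section. Over a compact interval of length less than $\pi/\lambda$, it has at least one section.
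\end{lem}

\begin{proof}
If a nilpotent Lie algebra is the sum of two subalgebras $\mathfrak a$ and $\mathfrak b$, then its group equals $\exp\mathfrak a\cdot\exp\mathfrak b$. Indeed, by induction on the dimension every element has the form $g_1\exp(x+y)g_2$, with $g_1\in\exp\mathfrak a$, $g_2\in\exp\mathfrak b$, $x\in\mathfrak a$, $y\in\mathfrak b$ and $x+y$ central. Then $[x,y]=[x,x+y]=0$, so $\exp(x+y)=\exp x\exp y$.

By Lemma \ref{split}, each $g\in\exp\fq_\theta$ is thus a product $g_1g_2$ of sections over $[a,\theta]$ and $[\theta,b]$. The same holds for a shorter interval $[a,b]$, since it lies in an interval as in Lemma \ref{split}.

Let $s$ and $s'$ be sections of the torsor over $[a,\theta]$ and $[\theta,\theta']$. Write $s'=sg_1g_2$ at $\theta$. Then $sg_1$ and $s'g_2^{-1}$ glue to a section over $[a,\theta']$. Since $[a,b]$ can be subdivided into finitely many intervals which carry sections, existence follows. Uniqueness follows from $\Gamma([a,b],\fq)=0$.
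\end{proof}

\subsection{Canonical sections}
For $d\in\R$ put
$$I_i(d)=\Bigl(d-\frac{\pi}{2\lambda_i},\ d+\frac{\pi}{2\lambda_i}\Bigr),\qquad i=1,\dots,\ell .$$
Let $\cP$ be a $\Lambda$-torsor. A {\em tower} of $\cP$ over nested intervals $I_1\supset\dots\supset I_\ell$ is a family $s_i\in\Gamma(I_i,\cP/\Lambda^{i+1})$ in which $s_i$ lifts the restriction of $s_{i-1}$. The last member $s_\ell$ is a section of $\cP$ itself. When $s_1,\dots,s_{i-1}$ are given, the local choices of $s_i$ form a torsor under $\Lambda^i/\Lambda^{i+1}$. Towers of $\fn$ are defined in the same way, and $\exp$ identifies them with towers of $\Lambda$.

\begin{dfn}
The {\em Stokes algebra} $\fs_d$ is the Lie algebra of towers of $\fn$ over the open intervals $I_i(d)$. A tower is determined by the germ of its last member at $d$, so we regard $\fs_d$ as a subalgebra of $\fn_d$.
\end{dfn}

This definition involves only the sheaf $\fn$ and the orders of exponential decay. Hence it is invariant under changes of normal coordinates, and $\sigma\fs_d=\fs_{-d}$.

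The towers do not change if each $I_i(d)$ is replaced by a slightly smaller compact interval. By Lemma \ref{section}, each member then lifts to the next level. By Lemma \ref{split}, the lifts to level $\lambda_i$ form an affine space whose dimension is the multiplicity of $I_i(d)$ as a decay interval. Thus $\dim\fs_d$ is the number of decay intervals with midpoint $d$. It follows that $\cD=-\cD$ and
\begin{equation}\label{dim}
\sum_{d\in\cD\bmod2\pi}\dim_\C\fs_d=\iota(M,p).
\end{equation}

Let $\dots<d_0<d_1<\dots$ be the singular directions in $\R$.

\begin{propos}\label{canonical}
Every $\Lambda$-torsor $\cP$ on $\R$ has a unique family of sections $e_\nu\in\Gamma([d_\nu,d_{\nu+1}],\cP)$ such that
\begin{equation}\label{jump}
e_\nu=e_{\nu-1}g_\nu\ \text{ at }d_\nu,\qquad g_\nu\in\exp\fs_{d_\nu}.
\end{equation}
\end{propos}

\begin{proof}
Let $d$ be nonsingular. Applying Lemma \ref{section} to one level after another, we see that $\cP$ has a unique tower over the {\em closed} intervals $\overline{I_i(d)}$. Sections over compact intervals extend to neighborhoods, so by uniqueness this tower is locally constant in $d$. As $d$ runs through $(d_\nu,d_{\nu+1})$, the towers therefore glue to one tower over the intervals
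$$\Bigl(d_\nu-\frac\pi{2\lambda_i},\ d_{\nu+1}+\frac\pi{2\lambda_i}\Bigr).$$
Let $e_\nu$ be its last member. The towers with indices $\nu-1$ and $\nu$ are both defined over the intervals $I_i(d_\nu)$, and there they differ by a tower of $\Lambda$. This gives \eqref{jump}.

Conversely, let $(e_\nu)$ satisfy \eqref{jump}, and let $d\in(d_0,d_1)$. Denote by $g_{\nu,i}$ the members of the tower $g_\nu$. On $\overline{I_i(d)}\cap[d_\nu,d_{\nu+1}]$ define, modulo $\Lambda^{i+1}$,
$$s_i=\begin{cases}e_\nu\,(g_{1,i}\cdots g_{\nu,i})^{-1},&\nu\ge0,\\ e_\nu\,g_{\nu+1,i}\cdots g_{0,i},&\nu<0.\end{cases}$$
If the factor $g_{\mu,i}$ is used at $\theta$, then $d_\mu$ lies between $d$ and $\theta$ and differs from $d$. So $\theta\in I_i(d_\mu)$, and the factor is defined. By \eqref{jump} the formulas agree at the points $d_\nu$. Hence $(s_i)$ is the unique tower over the intervals $\overline{I_i(d)}$. Its last member is $e_0$ near $d$. This determines $e_0$, and the same argument applies to each $e_\nu$.
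\end{proof}

\section{Holomorphic classification and convergence}

If $\ell=0$, then $\Lambda$ is trivial by Proposition \ref{exp}. The realizations of any $\wh H$ are then unique, and they glue to a bounded holomorphic map off $X$. By Riemann's extension theorem $\wh H$ converges, and Theorem 1 holds with $\cD=\emptyset$. In Sections 5.1--5.3 we assume $\ell\ge1$.

\subsection{Completeness of the invariants}
Apply Proposition \ref{canonical} to the torsor of realizations of $\wh H$. We obtain the canonical realizations, and the relations $\bH_{d+}=\bH_{d-}\circ\exp V_d$ with $V_d\in\fs_d$. By uniqueness they are $2\pi$-periodic. The involution $\sigma(H,\wt H)=(\wt H^\dagger,H^\dagger)$ acts on realizations and reverses directions. Again by uniqueness, $\sigma\bH_{d\pm}=\bH_{(-d)\mp}$, and so $\sigma V_d=-V_{-d}$. Thus $(V_d)\in\St(M,p)$. This space is the fixed set of an antilinear involution of $\bigoplus\fs_d$. By \eqref{dim}, its real dimension is $\iota(M,p)$.

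Composing $\wh H$ with a biholomorphism of the target does not change the $V_d$. Conversely, let two marked hypersurfaces, normalized by \eqref{tangent}, have the same multipliers. Then the maps $H_2\circ H_1^{-1}$ formed from their canonical realizations agree near each singular direction. They define a bounded holomorphic map off $X$ near the origin. This map extends across $X$, and its Taylor series is $\wh H_2\circ\wh H_1^{-1}$. This proves (i).

\subsection{Construction of a hypersurface with given multipliers}
Let $(V_d)\in\St(M,p)$, and write $\exp V_d=(h_d,\wt h_d)$. The condition $\sigma V_d=-V_{-d}$ gives
\begin{equation}\label{real}
h_{-d}^\dagger=\wt h_d^{\,-1}.
\end{equation}

\smallskip\noindent{\em Gluing the ambient space.} Let $\varepsilon>0$ be small. Take a smooth function $\eta$ on $\R$ which equals $1$ on $(-\infty,\varepsilon]$ and $0$ on $[2\varepsilon,\infty)$. For $\arg w$ near $[d_\nu,d_{\nu+1}]$ put
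$$\phi_\nu=\id+\eta(\arg w-d_\nu)\,(h_{d_\nu}-\id).$$
Then $\phi_\nu=\phi_{\nu-1}\circ h_{d_\nu}$ near the direction $d_\nu$, and $\phi_\nu-\id$ is flat with all its real derivatives.

The direct images of the standard complex structure under the $\phi_\nu$ agree on the overlaps. They define a complex structure off $X$ near $0$ which differs from the standard one by a tensor flat with all its derivatives. It therefore extends across $X$ as a smooth integrable almost complex structure. By the Newlander--Nirenberg theorem \cite{NN}, it has a smooth holomorphic chart $F$ with $F(0)=0$.

The maps $F\circ\phi_\nu$ are holomorphic and regular, and they have a common invertible Taylor series $\wh H$. Composing with the inverse of $\wh H^1$, we arrange \eqref{tangent}. Denote by $H_{d\pm}$ the two maps adjacent to $d$, and put $\wt H_{d\pm}=(H_{(-d)\mp})^\dagger$. By construction and by \eqref{real},
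\begin{equation}\label{glue}
(H_{d+},\wt H_{d+})=(H_{d-},\wt H_{d-})\circ\exp V_d .
\end{equation}

\smallskip\noindent{\em Gluing the hypersurface.} Parametrize $\cM$ by $(z,\chi,\tau)$. Each pair $(H,\wt H)$, followed by the projection to $(z^*,\chi^*,\tau^*)$, is a regular map of the form $\id+O(\tau^2)$, and so has a regular inverse. Hence the image of $\cM$ is the graph of a regular function, $w^*=\Theta_\nu(z^*,\chi^*,\tau^*)$.

Since $\exp V_d$ preserves $\cM$, \eqref{glue} shows that the $\Theta_\nu$ agree on the overlaps. They are bounded, and so define a function $\Theta^*$ holomorphic at $0$. Its Taylor series is the complex defining function of the formal real hypersurface $\wh H(M)$. Thus $M^*=\wh H(M)$ is real-analytic, and our pairs are realizations of $\wh H$. By \eqref{glue} and Proposition \ref{canonical} they are the canonical ones. This proves (ii).

\subsection{The action of formal automorphisms}
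A formal automorphism $\wh A$ of $(M,p)$ acts on marked hypersurfaces by $\wh H\mapsto\wh H\circ\wh A$. By (i) and (ii), it acts on $\St(M,p)$. Two classes of marked hypersurfaces lie in one orbit exactly when the underlying germs are biholomorphic. The class of $\wh H$ is fixed by $\wh A$ exactly when $\wh H\circ\wh A\circ\wh H^{-1}$ converges. It remains to see that the action is polynomial.

The last component of $\wh A$ is $w$ times a unit with real constant term. So realizations of $\wh A$ carry the direction $d$ to $d'=d$ or $d'=d+\pi$, according to the sign of this term. Pullback by them preserves orders of exponential decay, and hence the sheaves $\fn^i$. The composition of a tower for $\wh H$ with a tower for $\wh A$ is therefore a tower for $\wh H\circ\wh A$. Thus the canonical realizations of $\wh H\circ\wh A$ are $\bH_{d'\pm}\circ\bA_{d\pm}$, where $\bA_{d\pm}$ are those of $\wh A$. Consequently
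$$V_d(\wh H\circ\wh A)=\bigl(\bA_{d-}^{*}V_{d'}(\wh H)\bigr)*V_d(\wh A).$$
The pullback $\bA_{d-}^*$ is linear, and the product $*$ is polynomial. This finishes the proof of Theorem 1.

\subsection{Proof of Theorem 2}
A holomorphically degenerate germ has divergent formal automorphisms \cite{BER97}. For a holomorphically nondegenerate germ of finite type, all formal equivalences onto real-analytic hypersurfaces converge \cite{Mir,BMR}. In the remaining case, $\wh H$ converges exactly when $(M^*,\wh H)$ is equivalent to $(M,\id)$. By Theorem 1, this holds for all $\wh H$ if and only if $\iota(M,p)=0$.

The estimate \eqref{bound} follows from \eqref{r}, \eqref{iota} and Proposition \ref{levels}.

Let $N=2$, and take a Levi-nondegenerate point $p'$ near $p$. Analytic continuation embeds $\fn_\theta$ as a nilpotent subalgebra of $\C\otimes\hol(M,p')$. By Cartan \cite{Ca}, the latter algebra is either $\mathfrak{sl}(3,\C)$ or of dimension at most $3$. A nilpotent subalgebra of $\mathfrak{sl}(3,\C)$ has dimension at most $3$, as one sees by decomposing $\C^3$ into its generalized weight spaces. So $\dim\fn_\theta\le3$. By \eqref{basis}, the mean value of $\dim\fn_\theta$ is half the number of nonzero $q_j$. Hence at most six of the $q_j$ are nonzero, and $\iota(M,p)\le6(m-1)$. The next example shows that this is sharp, and completes the proof.

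\begin{ex}
Let $m\ge2$. Define $\psi(z,\bar z)$ near $z=1$ by $|z|^2e^{-4\psi}+e^{-2\psi}=2$. The map $(z,t)\mapsto(ze^{2it},e^{it})$ sends $\{\im t=\psi\}$ locally biholomorphically into a sphere. Put $t=w^{1-m}$. We obtain the hypersurface
$$M=\bigl\{w=\xi\,(1+i\xi^{m-1}\psi(z,\bar z))^{1/(1-m)},\ \ \xi\in\R\text{ small}\bigr\},$$
which has nonminimality order $m$ at $p=(1,0)$. The six root vectors of $\mathfrak{sl}(3,\C)$ pull back to symmetries of $\cM$. Both components of each have the form $e^{i\mu t}(a(z)\partial_z+b(z)\partial_t)$ in the respective variables, where $\mu$ runs through $\pm1,\pm1,\pm2$. In every direction with $\im t\ne0$, three of them are exponentially small of order $m-1$. Hence six of the $q_j$ have degree $m-1$, and $\iota(M,p)=6(m-1)$.
\end{ex}

\section{A hypersurface with dense equivalence classes}

In this section we prove Theorem 3. The proof is independent of Sections 2--5.

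\subsection{Construction}
Let $S\subset\mathbb{CP}^2$ be the sphere defined by the Hermitian form $|x_1|^2+|x_2|^2-2|x_3|^2$, and let $A$ be the trace-free part of $i\operatorname{diag}(\alpha,1,0)$. Choose $C\in\mathfrak{su}(2,1)$ with all off-diagonal entries nonzero, and so small that $\|\operatorname{ad}C\|<1$. Let $Y(t)$ be the multivalued solution of
$$Y'=Y\,(A+C/t),\qquad Y(1)=I .$$
Then $\det Y=1$, and $Y(t)\in\mathrm{SU}(2,1)$ for $t>0$. Put $w=1/t$ and $U(w,s)=Y(t)^{-1}Y(t+s)$. We have
$$U_s=U\Bigl(A+\frac{wC}{1+sw}\Bigr),\qquad U(w,0)=I .$$
So $U$ is single-valued and holomorphic for $|sw|<1$, and $U(0,s)=e^{sA}$. With $\mathbf e(z)=(z,1,1)^t$, define maps into $\mathbb{CP}^2$ by
$$\Pi(z,t)=[Y(t)\mathbf e(z)],\qquad\Xi_w(z,s)=[U(w,s)\mathbf e(z)].$$
They satisfy
\begin{equation}\label{Pi}
\Pi(z,t+s)=Y(t)\,\Xi_w(z,s),\qquad\Xi_0(z,s)=[ze^{i\alpha s}:e^{is}:1].
\end{equation}
In particular $\Xi_0$ is locally biholomorphic, and so is $\Pi$ for bounded $z$ and large $|t|$.

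For real $\xi$ and $y$, consider the condition $\Xi_\xi(z,iy)\in S$. At $\xi=0$ it reads $|z|^2e^{-2\alpha y}+e^{-2y}=2$. Near $\{|z|=1,\ \xi=0,\ y=0\}$ it is therefore equivalent to $y=\psi(z,\bar z,\xi)$, with $\psi$ real-analytic. We define
$$M=\Bigl\{\Bigl(z,\ \frac{\xi}{1+i\xi\psi(z,\bar z,\xi)}\Bigr):\ |z|\text{ close to }1,\ \xi\in\R\text{ small}\Bigr\}.$$
This is a real-analytic hypersurface. It contains an annulus in $X=\{w=0\}$, and its tangent space there is $\{\im w=0\}$. For $\xi\ne0$ its points have $t=1/\xi+i\psi$. By \eqref{Pi}, a branch of $\Pi$ maps each of the parts $\xi>0$ and $\xi<0$ into a projective image of $S$. So $M$ is spherical off $X$. Let $M_z$ be its germ at $(z,0)$, for $|z|=1$.

\subsection{Equivalent points}
We have $\Xi_0(z,2\pi)=\Xi_0(e^{2\pi i\alpha}z,0)$. By the implicit function theorem,
$$\Xi_w(z,2\pi)=\Xi_w\bigl(f(z,w),s(z,w)\bigr),\qquad f(z,0)=e^{2\pi i\alpha}z,\quad s(z,0)=0,$$
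with holomorphic $f$ and $s$. Thus $\Pi(z,t+2\pi)=\Pi(f,t+s)$. It follows that the local biholomorphism
$$\Bigl(z,\frac w{1+2\pi w}\Bigr)\longmapsto\Bigl(f(z,w),\frac w{1+s(z,w)w}\Bigr)$$
sends the part $\xi>0$ of $M_z$ into $M$. By analyticity it maps $M_z$ onto $M_{e^{2\pi i\alpha}z}$.

Conversely, let $(f,g)\colon M_{z_0}\to M_{z_1}$ be any biholomorphism. It preserves $X$, and it preserves the tangent spaces of $M$ along $X$. So $g_w(z,0)$ is real, and hence is a constant $\lambda\ne0$. Therefore $1/g=t/\lambda+s(z,w)$ with $s$ holomorphic at $(z_0,0)$. By Poincar\'e's theorem \cite{Po}, a local biholomorphism between pieces of spheres is projective. Hence
$$\Pi(f,t/\lambda+s)=\gamma\,\Pi(z,t)$$
for some $\gamma\in\mathrm{SL}(3,\C)$ and suitable branches. By analytic continuation this holds on the universal cover of a punctured neighborhood of $t=\infty$.

Put $G(t)=Y(t/\lambda)^{-1}\gamma Y(t)$. Replace $t$ by $t+u$ with $u$ small, and write $w_u=w/(1+uw)$. By \eqref{Pi},
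\begin{equation}\label{G}
G(t)\,\Xi_w(z,u)=\Xi_{\lambda w}\bigl(f(z,w_u),\,u/\lambda+s(z,w_u)\bigr).
\end{equation}
Both $\Xi_w$ and the right-hand side are holomorphic near $(z,u,w)=(z_0,0,0)$ and locally biholomorphic in $(z,u)$. A projective map depends holomorphically on four points in general position and their images. So the class of $G$ in $\mathrm{PGL}(3,\C)$ is single-valued and holomorphic at $w=0$. Since $\det G=1$, the same is true of $G$.

The matrix $G$ satisfies
$$G'=G\,(A+C/t)-(A/\lambda+C/t)\,G .$$
The only finite singularity of this system is a Fuchsian one at $t=0$. Hence $G$ is single-valued on $\C\setminus\{0\}$ and has at most a pole at $0$. So $G=\sum_{j=0}^\nu G_jt^{-j}$ with $G_\nu\ne0$. The coefficient of $t^{-\nu-1}$ gives $\nu G_\nu=[C,G_\nu]$, and $\|\operatorname{ad}C\|<1$ forces $\nu=0$. Thus $G$ is constant, and
$$GC=CG,\qquad GAG^{-1}=A/\lambda .$$
As $\alpha$ is irrational, the three eigenvalues of $A$ are distinct and nonzero. Their set is invariant under multiplication by the real number $\lambda$ only if $\lambda=1$. Then $G$ is diagonal. Since it commutes with $C$, it is scalar. Now \eqref{G} at $(z_0,0,0)$ gives, with $s_0=s(z_0,0)$,
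$$[z_0:1:1]=[z_1e^{i\alpha s_0}:e^{is_0}:1].$$
So $s_0\in2\pi\Z$ and $z_1/z_0\in e^{2\pi i\alpha\Z}$.

\subsection{End of the proof of Theorem 3}
Fix $j$. The $j$-jets of hypersurfaces equivalent to the $j$-jet of $M_1$ form an orbit of a real algebraic group, which is a semialgebraic set. The jet of $M_z$ depends real-analytically on $z$. So the points $z$ of the circle at which $M_z$ is equivalent to $M_1$ to order $j$ form a finite union of points and arcs. This set is nonempty and invariant under an irrational rotation, and hence is the whole circle. By the theorem of \cite{Za} quoted in the introduction, all the germs $M_z$ are formally equivalent.

Finally, a Borel biholomorphic invariant restricts to a measurable function of $z$ which is invariant under the rotation by $2\pi\alpha$. This rotation is ergodic. Any sequence of such invariants is therefore constant on a subset of full measure in the circle. The equivalence classes in the circle are countable, so this subset contains inequivalent germs. This proves Theorem 3.

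\begin{thebibliography}{99}

\bibitem{Ar} M. Artin, {\em On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem{BV} D. G. Babbitt and V. S. Varadarajan, {\em Local moduli for meromorphic differential equations}, Ast\'erisque 169--170 (1989).

\bibitem{BER97} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, {\em Parametrization of local biholomorphisms of real analytic hypersurfaces}, Asian J. Math. 1 (1997).

\bibitem{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, {\em Real Submanifolds in Complex Space and Their Mappings}, Princeton University Press, 1999.

\bibitem{BER00} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, {\em Convergence and finite determination of formal CR mappings}, J. Amer. Math. Soc. 13 (2000).

\bibitem{BMR} M. S. Baouendi, N. Mir and L. P. Rothschild, {\em Reflection ideals and mappings between generic submanifolds in complex space}, J. Geom. Anal. 12 (2002).

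\bibitem{Br} B. L. J. Braaksma, {\em Multisummability of formal power series solutions of nonlinear meromorphic differential equations}, Ann. Inst. Fourier 42 (1992), 517--540.

\bibitem{Ca} \'E. Cartan, {\em Sur la g\'eom\'etrie pseudo-conforme des hypersurfaces de l'espace de deux variables complexes}, I, Ann. Mat. Pura Appl. 11 (1933); II, Ann. Scuola Norm. Sup. Pisa 1 (1932).

\bibitem{CM} S. S. Chern and J. K. Moser, {\em Real hypersurfaces in complex manifolds}, Acta Math. 133 (1974), 219--271.

\bibitem{DJL} G. Della Sala, R. Juhlin and B. Lamel, {\em Deformations of CR manifolds, parametrizations of automorphisms, and applications}, Math. Res. Lett. 22 (2015).

\bibitem{DL} J. Denef and L. Lipshitz, {\em Ultraproducts and approximation in local rings II}, Math. Ann. 253 (1980).

\bibitem{Ea} M. S. P. Eastham, {\em The Asymptotic Solution of Linear Differential Systems}, Clarendon Press, 1989.

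\bibitem{Eb} P. Ebenfelt, {\em On the analyticity of CR mappings between nonminimal hypersurfaces}, Math. Ann. 322 (2002).

\bibitem{EKL} P. Ebenfelt, I. Kossovskiy and B. Lamel, {\em The equivalence theory for infinite type hypersurfaces in $\C^2$}, Trans. Amer. Math. Soc. 375 (2022); arXiv:1811.01649.

\bibitem{ELZ} P. Ebenfelt, B. Lamel and D. Zaitsev, {\em Finite jet determination of local analytic CR automorphisms and their parametrization by 2-jets in the finite type case}, Geom. Funct. Anal. 13 (2003).

\bibitem{Han} C.-K. Han, {\em Complete differential system for the mappings of CR manifolds of nondegenerate Levi forms}, Math. Ann. 309 (1997).

\bibitem{JL} R. Juhlin and B. Lamel, {\em On maps between nonminimal hypersurfaces}, Math. Z. 273 (2013).

\bibitem{Ko} M. Kol\'a\v r, {\em Normal forms for hypersurfaces of finite type in $\C^2$}, Math. Res. Lett. 12 (2005).

\bibitem{KL} I. Kossovskiy and B. Lamel, {\em On the analyticity of CR-diffeomorphisms}, Amer. J. Math. 140 (2018).

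\bibitem{KLS} I. Kossovskiy, B. Lamel and L. Stolovitch, {\em Equivalence of three-dimensional Cauchy-Riemann manifolds and multisummability theory}, Adv. Math. 397 (2022); arXiv:1612.05020.

\bibitem{KS} I. Kossovskiy and R. Shafikov, {\em Divergent CR-equivalences and meromorphic differential equations}, J. Eur. Math. Soc. 18 (2016); arXiv:1309.6799.

\bibitem{KS2} I. Kossovskiy and R. Shafikov, {\em Analytic differential equations and spherical real hypersurfaces}, J. Differential Geom. 102 (2016); arXiv:1401.4724.

\bibitem{KZ} I. Kossovskiy and D. Zaitsev, {\em Convergent normal form and canonical connection for hypersurfaces of finite type in $\C^2$}, Adv. Math. 281 (2015).

\bibitem{LM} B. Lamel and N. Mir, {\em Finite jet determination of local CR automorphisms through resolution of degeneracies}, Asian J. Math. 11 (2007); arXiv:math/0609380.

\bibitem{LR} M. Loday-Richaud, {\em Stokes phenomenon, multisummability and differential Galois groups}, Ann. Inst. Fourier 44 (1994).

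\bibitem{MaR} B. Malgrange and J.-P. Ramis, {\em Fonctions multisommables}, Ann. Inst. Fourier 42 (1992).

\bibitem{MR} J. Martinet and J.-P. Ramis, {\em Probl\`emes de modules pour des \'equations diff\'erentielles non lin\'eaires du premier ordre}, Publ. Math. IH\'ES 55 (1982).

\bibitem{Me} F. Meylan, {\em A reflection principle in complex space for a class of hypersurfaces and mappings}, Pacific J. Math. 169 (1995).

\bibitem{Mir} N. Mir, {\em Formal biholomorphic maps of real analytic hypersurfaces}, Math. Res. Lett. 7 (2000).

\bibitem{NN} A. Newlander and L. Nirenberg, {\em Complex analytic coordinates in almost complex manifolds}, Ann. of Math. 65 (1957).

\bibitem{Po} H. Poincar\'e, {\em Les fonctions analytiques de deux variables et la repr\'esentation conforme}, Rend. Circ. Mat. Palermo 23 (1907).

\bibitem{RS} J.-P. Ramis and Y. Sibuya, {\em Hukuhara domains and fundamental existence and uniqueness theorems for asymptotic solutions of Gevrey type}, Asymptotic Anal. 2 (1989).

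\bibitem{Vo} S. M. Voronin, {\em Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part}, Funct. Anal. Appl. 15 (1981).

\bibitem{Wa} W. Wasow, {\em Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.

\bibitem{Za} D. Zaitsev, {\em Formal and finite order equivalences}, Math. Z. 269 (2011).

\end{thebibliography}

\end{document}
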